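\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{THEOREM}[section]
\newtheorem{lemma}[theorem]{LEMMA}
\newtheorem{corollary}[theorem]{COROLLARY}
\newcommand{\R}{\mathbb R}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\pf}{\noindent{\it Proof:} }
\newcommand{\bull}{\hfill$\Box$}
\begin{document}

\title{The Sharp Decay Condition for Inverse Scattering at a Fixed Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let two short-range electromagnetic potentials in $\R^n$, $n\ge3$, have the same scattering matrix at one positive energy. We prove that the electric potentials and the magnetic fields coincide if the moments $M_k$ of the difference at infinity satisfy Carleman's condition $\sum M_k^{-1/k}=\infty$. For example, a difference of size $\exp(-c|x|/\log|x|)$ is allowed. The proof rests on a completeness theorem for products of averaged scattering solutions. We obtain the same result for electric potentials in the plane, under a mild additional bound on the moments.

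The condition is optimal in every dimension $n\geq2$. For every decay rate that violates it we construct a nonzero real potential with that decay whose scattering matrix at the given energy is the identity.
\end{abstract}

\section{Introduction}

Consider the Schr\"odinger equation
\begin{equation}
(i\nabla+A)^2u+Vu=Eu,\qquad E>0,
\end{equation}
in $\R^n$, with real potentials that are $O(|x|^{-\rho})$ at infinity, $\rho>1$. Let $S(E)$ be its scattering matrix. We ask how close two pairs $(V_1,A_1)$, $(V_2,A_2)$ must be at infinity for $S_1(E)=S_2(E)$ to imply that $V_1=V_2$ and ${\rm curl}A_1={\rm curl}A_2$.

For $n\ge3$ two kinds of answer are known. Weder \cite{we2}, extending \cite{we1}, proved that the averaged scattering solutions are complete on bounded domains. He deduced uniqueness for general short-range potentials that are equal outside a ball. Novikov \cite{no} proved uniqueness when both potentials decay exponentially; see also \cite{uv}, and \cite{er,psu} for magnetic potentials. Neither result contains the other. Radial potentials with analytic tails are treated in \cite{dn}. In the plane, uniqueness is known for compact support \cite{bu}, for decay faster than every Gaussian \cite{gst}, and for exponential decay if one of the potentials is small \cite{gn}.

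In the negative direction, there are transparent potentials, that is, $V\ne0$ with $S(E)=I$. In $\R^3$ the examples of Newton and Sabatier \cite{ne,sa} decay like $|x|^{-3/2}$. In $\R^2$ Grinevich and Novikov \cite{gn} found radial examples in the Schwartz class.

We determine the threshold between these two behaviours. Let $0<m_1\le m_2\le\cdots$, and put
\begin{equation}\label{om}
\omega(r):=\inf_{k\ge0}\,(m_k/r)^k ,
\end{equation}
where the term $k=0$ is $1$. This function is nonincreasing and decays faster than every power. Our hypothesis is
\begin{equation}\label{dif}
|V_1(x)-V_2(x)|+|A_1(x)-A_2(x)|\le C\omega(|x|)\quad\text{for large }|x|,
\end{equation}
together with
\begin{equation}\label{car}
\sum_k 1/m_k=\infty .
\end{equation}
If $M_k$ is the supremum of $|x|^k$ times the left side of \eqref{dif} outside a ball, one may take $m_k=(M_k/M_0)^{1/k}$. Thus \eqref{car} is Carleman's condition, and no regularity of the decay rate is required. We prove the following.
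\begin{itemize}
\item For $n\ge3$, \eqref{dif} and \eqref{car} imply uniqueness for general short-range electromagnetic potentials (Theorem \ref{main}).
\item For $n=2$ the same holds for electric potentials if also $m_k=O(k^{5/4})$ (Theorem \ref{plane}).
\item For every $n\ge2$, if \eqref{car} fails there is a bounded transparent potential that is $O(\omega(|x|))$ (Theorem \ref{trans}).
\end{itemize}
Bounded $m_k$ gives the case of \cite{we2}, and $m_k=Ck$ gives exponential decay, now required only of the difference. Taking $m_k=Ck\log(k+1)$, we get uniqueness in all dimensions $n\geq2$ when the difference is $O(e^{-c|x|/\log|x|})$. For every $p>1$ there are transparent potentials that are $O(e^{-|x|/\log^p|x|})$. Two points are left open: whether the additional bound in the plane can be dropped, and whether our transparent potentials can be made smooth at the origin.

The proofs for exponential decay continue Faddeev's solutions analytically in the complex momentum. This is not available here. We use instead a Carleman weight that is essentially $\tau x_1$ on a large ball, and whose slope is then lowered to zero across a sequence of shells. The even part of the weight pays for each reduction, and \eqref{car} says that the total reduction can be as large as we wish.

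Several ingredients are borrowed. The passage from scattering solutions to complex geometrical optics solutions \cite{su} follows the plan of \cite{we1,uv,psu}. Convexified Carleman weights are classical; see \cite{gst} for their use in this problem. The magnetic amplitudes are handled as in \cite{er,psu}. In the plane we use a device of \cite{bc} for minimal solutions, and only linear phases, as Feizmohammadi \cite{fe} does for the boundary value problem. The transparent potentials come from an integral equation of Newton--Sabatier type \cite{cs}, posed from infinity, and from the infinite convolution in the Denjoy--Carleman theorem \cite[Section 1.3]{ho}.

Section 2 collects facts from stationary scattering theory. Section 3 contains the Carleman estimates and Section 4 the completeness theorem. Uniqueness is proved in Section 5, and its optimality in Section 6.

\section{Basic Results}

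By scaling we take $E=1$; this multiplies the $m_k$ by a constant. We write $\jx=(1+|x|^2)^{1/2}$, $L^2_s=\jx^{-s}L^2$, $H^k_s=\jx^{-s}H^k$, and $\|\cdot\|$ for the $L^2$ norm. Throughout, the potentials are real and satisfy
\begin{equation}\label{sr}
A\in W^{1,\infty},\quad V\in L^n_{\rm loc},\quad |V|+|A|+|\nabla A|\le C|x|^{-\rho}\ \text{ for large }|x|,\quad\rho>1 .
\end{equation}
For $n=2$ we assume in addition that $V$ is bounded and $A=0$. Put
\[
Q=2iA\cdot\nabla+i\,{\rm div}A+A^2+V,\qquad H=-\Delta+Q,\qquad P=H-1,\qquad P_0=-\Delta-1 .
\]
A solution of $Pu=0$ is called \emph{tempered} if $u\in L^2_{-k}$ for some $k$. If $u$ and $Pu$ are in $L^2_{\rm loc}$, then $u\in H^2_{\rm loc}$. For $\tau\ge1$ and $|\nabla w|\le3\tau$, Caccioppoli's inequality gives
\begin{equation}\label{cac}
\|e^{-w}\nabla u\|\le C\tau\|e^{-w}u\|+C\tau^{-1}\|e^{-w}Pu\| .
\end{equation}

We use the following known facts; see \cite{ag} and \cite[Section 2]{we2}. The limits $\mathcal R_\pm=(H-1\mp i0)^{-1}$ are bounded from $L^2_s$ to $H^2_{-s}$ for $s>1/2$. With $\mathcal R^0_\pm$ the free resolvents, $\mathcal R_\pm=\mathcal R^0_\pm(I-Q\mathcal R_\pm)$. For $f\in L^2(\mathbb S^{n-1})$ the averaged scattering solutions are
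\[
\phi_{0,f}=\int_{\mathbb S^{n-1}}e^{ix\cdot\theta}f(\theta)\,d\theta,\qquad
\phi_{+,f}=(I-\mathcal R_+Q)\phi_{0,f}=\phi_{0,f}-\mathcal R^0_+Q\phi_{+,f}.
\]
They lie in $H^2_{-s}$ for all $s>1/2$, and, with $S=S(1)$ and a constant $c_n\ne0$,
\begin{equation}\label{S}
((S-I)f,g)=c_n(Q\phi_{+,f},\phi_{0,g}).
\end{equation}
Finally, Agmon's division theorem \cite[Section 3]{ag} states that
\begin{equation}\label{div}
\varphi\in L^2_s,\ s>\tfrac12,\ \ (\varphi,\phi_{0,g})=0\ \text{ for all }g
\quad\Longrightarrow\quad \mathcal R^0_\pm\varphi\in H^2_{s-1}.
\end{equation}

\begin{lemma}\label{temp}
Let $k\ge0$. If $f\in L^2_{k+1}$ is orthogonal to all the $\phi_{+,g}$, then $\mathcal R_-f\in H^2_k$. Every solution $u\in L^2_{-k}$ of $Pu=0$ is a limit in $H^1_{-k-1}$ of averaged scattering solutions.
\end{lemma}
\pf Write $\psi=\mathcal R_-f=\mathcal R_-^0\varphi$, where $\varphi=f-Q\psi$. Then $\varphi\in L^2_s$ for some $s>1/2$, and $(\varphi,\phi_{0,g})=(f,\phi_{+,g})=0$. By \eqref{div}, $\psi\in H^2_{s-1}$. Hence $s$ can be replaced by $\min(k+1,s+\rho-1)$, and after finitely many steps $\psi\in H^2_k$. Since $C_0^\infty$ is dense in $H^2_k$, we get $(f,u)=(P\psi,u)=0$. The Hahn--Banach theorem and \eqref{cac} give the second assertion.\bull

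Given two pairs of potentials, put $W=V_1-V_2$, $a=A_1-A_2$, and
\[
B(u_1,u_2)=\int \Big(ia\cdot(\bar u_2\nabla u_1-u_1\nabla\bar u_2)+(A_1^2-A_2^2+W)u_1\bar u_2\Big)dx .
\]

\begin{lemma}\label{orth}
If \eqref{dif} holds and $S_1=S_2$, then $B(u_1,u_2)=0$ for all tempered solutions of $P_1u_1=0$ and $P_2u_2=0$.
\end{lemma}
\pf We have $\psi:=\phi^{(1)}_{+,f}-\phi^{(2)}_{+,f}=\mathcal R^0_+(Q_2\phi^{(2)}_{+,f}-Q_1\phi^{(1)}_{+,f})$. By \eqref{S} and \eqref{div}, $\psi\in H^2_{s-1}$ for some $s>1/2$. Insert a cutoff $\chi(x/R)$ in Green's formula for $\psi$ and $\phi^{(2)}_{+,g}$. The commutator has coefficients $O(|x|^{-1})$, so it contributes nothing as $R\to\infty$. Thus $(P_2\psi,\phi^{(2)}_{+,g})=0$. As $P_2\psi=(Q_2-Q_1)\phi^{(1)}_{+,f}$, an integration by parts gives $B(\phi^{(1)}_{+,f},\phi^{(2)}_{+,g})=0$. The form $B$ is continuous on $H^1_{-k}\times H^1_{-k}$ for every $k$, so Lemma \ref{temp} completes the proof.\bull

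\section{Carleman Estimates}

Fix $0<\alpha\le\min(1/20,2\rho-2)$, and let
\[
\ell(t)=2\log t+(t^{-\alpha}-1)/\alpha,\qquad t\ge1 .
\]
Then $t\ell'(t)=2-t^{-\alpha}\in[1,2]$. For $x=(x_1,x')$ and $0<\mu\le1$ put $|x|_\mu=(x_1^2+\mu|x'|^2)^{1/2}$. The constants of this section are unchanged by orthogonal changes of coordinates.

\begin{lemma}\label{model}
There are $c_0\in(0,1)$, $\Lambda\ge4$ and $C$ with the following property. Let $R\ge1$, $\mu N\ge\Lambda$, and
\[
s=(R^2+|x|_\mu^2)^{1/2},\qquad w=\tau x_1+N\ell(s/R).
\]
Assume one of the following:

{\rm(a)} $\tau>0$, $\ \mu=\tau^2/(1+\tau^2)$, $\ N\le c_0\tau R$; in this case let $G=\mu NR^\alpha s^{-2-\alpha}$.

{\rm(b)} $\tau=0$, $\ N\le c_0\sqrt\mu R$; in this case let $G=\mu Ns^{-2}$.

\noindent Then, for $u\in C_0^\infty(\R^n)$ supported in $|x|\ge R-1$,
\begin{equation}\label{mod}
\int Ge^{2w}\big(|\nabla u|^2+(1+\tau^2)|u|^2\big)dx\le C\|e^wPu\|^2 .
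\end{equation}
\end{lemma}
\pf On the support of $u$ we have $s^2\le3\jx^2$, so
\begin{equation}\label{G}
G\ge c\mu N\jx^{-2-\alpha}\ge c\Lambda\jx^{-2\rho}.
\end{equation}
By \eqref{sr} and Sobolev's inequality, $\|e^wQu\|^2$ is at most $C/\Lambda$ times the left side of \eqref{mod}. It therefore suffices to treat $P_0$, with $C$ independent of $\Lambda$.

Put $v=e^wu$ and $\eta=\nabla w$. Then $e^wP_0u=T_sv+T_av$, where $T_s=-\Delta-1-|\eta|^2$ and $T_a=2\eta\cdot\nabla+\Delta w$. Integration by parts gives
\[
\|e^wP_0u\|^2=\|T_sv\|^2+\|T_av\|^2+\int 4w''(\nabla v,\nabla\bar v)+\big(4w''(\eta,\eta)-\Delta^2w\big)|v|^2 .
\]
For a vector $\xi$ write $\tilde\xi=(\xi_1,\sqrt\mu\,\xi')$. Let
\[
y=\tilde x/s,\qquad p=N\big(2-(R/s)^\alpha\big)s^{-2},\qquad \beta=\frac{\alpha(R/s)^\alpha}{2-(R/s)^\alpha}.
\]
Then $|y|\le1$, $s^{-2}\le p$, $|\Delta w|\le Cp$, $|\Delta^2w|\le Cp^2$, and
\[
\eta=\tau e_1+ps\,\tilde y,\qquad w''(\xi,\bar\xi)=p\big(|\tilde\xi|^2-(2-\beta)|y\cdot\tilde\xi|^2\big).
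\]
Let $\lambda$ be a real function with $|\lambda|\le Cp$ and $|\Delta\lambda|\le Cp^2$. We have
\[
\int\lambda\big(|\nabla v|^2-(1+|\eta|^2)|v|^2\big)={\rm Re}(T_sv,\lambda v)+\tfrac12\int\Delta\lambda\,|v|^2 .
\]
It follows that
\begin{equation}\label{pos}
\|e^wP_0u\|^2\ge\int 4I_1+2|\eta\cdot\nabla v|^2+(4I_0-Cp^2)|v|^2,
\end{equation}
where $I_1=w''(\nabla v,\nabla\bar v)-\lambda|\nabla v|^2$ and $I_0=w''(\eta,\eta)+\lambda(1+|\eta|^2)$. Put $X=\widetilde{\nabla v}$, so that $0\le|X|^2-\mu|\nabla v|^2\le|X_1|^2$.

In case (a) let $\kappa=ps/\tau$. Then $\kappa\le2c_0R/s\le Cc_0\beta$, and $p\le\kappa\tau^2$ because $s\tau\ge1$. Take
\[
\lambda=p\mu\big(1-(2-\beta)|y'|^2-\beta/2\big).
\]
We have $|y\cdot X|^2\le|y'|^2|X|^2+3|X_1||X|$ and $\eta\cdot\nabla v=\tau(X_1+\kappa\,y\cdot X)$. Hence, for small $c_0$,
\[
I_1\ge p\Big(\frac\beta2|X|^2-C|X_1||X|\Big)\ge\frac{p\beta}4|X|^2-\frac{Cp}{\beta\tau^2}|\eta\cdot\nabla v|^2,
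\]
and $p/(\beta\tau^2)\le Cc_0$. Moreover $\tilde\eta=\tau(e_1+O(\kappa))$ and $\mu(1+|\eta|^2)=\tau^2(1+O(\kappa))$. Therefore
\[
I_0=p\tau^2\big(2-(2-\beta)|y|^2-\beta/2+O(\kappa)\big)\ge p\tau^2(\beta/2-C\kappa).
\]
For small $c_0$ the right side of \eqref{pos} is thus at least $c\int p\beta\mu\,(|\nabla v|^2+(1+\tau^2)|v|^2)$. Since $p\beta\mu=\alpha G$ and $|\eta|\le2\tau$, this proves \eqref{mod}.

In case (b) take $\lambda=p\mu/2$. Here $\eta\cdot\nabla v=ps\,y\cdot X$, $|\eta|^2\le4c_0^2\mu$ and $p\le2c_0^2\mu$. Hence
\[
I_1\ge\tfrac12p\mu|\nabla v|^2-\tfrac2N|\eta\cdot\nabla v|^2,\qquad I_0\ge p\mu\big(\tfrac12-8c_0^2\big).
\]
As $N\ge4$ and $p\mu\ge G$, \eqref{mod} follows from \eqref{pos}.\bull

We now glue these weights together. Parts (iv) and (v) below are needed only for $n=2$.

\begin{lemma}\label{glue}
Assume \eqref{car}. There are arbitrarily large numbers $R_1$ with the following property. If $2\Lambda\le N_0\le R_1^{1/2}$ and $\tau\ge N_0/c_0$, there are a Lipschitz function $w$ and a function $G\ge c\jx^{-3}$ such that:

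{\rm(i)} $|\nabla w|\le3\tau$, the function $|x||\nabla w|$ is bounded, and for $|x|\le R_1$,
\[
N_0\log\jx-C_0\le w-\tau x_1\le2N_0\log\jx .
\]

{\rm(ii)} $\omega(|x|)\,e^{w(x)+w(-x)}\le C_0$ on $\R^n$.

{\rm(iii)} For $u\in C_0^\infty(\R^n)$,
\[
\int Ge^{2w}(|\nabla u|^2+|u|^2)+\tau^2\int_{|x|\le2}e^{2w}|u|^2\le C\|e^wPu\|^2 .
\]

{\rm(iv)} $w\ge\tau/8+3\log\jx-C_0$ if $|x|\ge1$ and $x_1\ge|x|/2$.

{\rm(v)} If $m_k=O(k^{5/4})$ and $N_0=R_1^{1/2}$, then $G\ge cR_1^{1/20}\jx^{-2}$.

\noindent The constants $c,C$ are independent of $R_1,N_0,\tau$. The constant $C_0$ depends on $N_0$, but not otherwise on $R_1$ or $\tau$.
\end{lemma}
\pf We fix a small $\varepsilon\le\min(c_0/2,1/80)$ and then a large $K\geq12\varepsilon^{-2}$.

{\it Step 1: the radii.} Replacing $m_k$ by $\max(m_k,k)$ increases $\omega$ and preserves \eqref{car}, by Cauchy's condensation test. So assume $m_k\ge k$. Let $\mathcal N(r)=\#\{k:m_k\le r/e\}$ and $\delta(r)=\mathcal N(r)/r\le1$. Then
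\begin{equation}\label{tail}
\omega(r)\le(er/R)^{-\mathcal N(R)},\qquad r\ge R.
\end{equation}
Since $\int\mathcal N(r)r^{-2}dr=\sum(em_k)^{-1}=\infty$, we have $\sum_i\delta(K^i)=\infty$.

We select powers of $K$ inductively, starting from one where $\delta>0$. After $r$, we take the first larger power $r'$ with $\delta(r')\ge\delta(r)(r/r')^{1/4}$. It exists because the series diverges. The skipped terms add up to at most $C\delta(r)$, so the sum of $\delta$ over the selected radii still diverges. Let $R_1<R_2<\cdots$ be a tail of the selected sequence, with $R_1$ large, and put $\delta_j=\delta(R_j)$. Then $\delta_j\ge cR_j^{-1/4}$, with $c$ independent of the tail.

{\it Step 2: the parameters.} Put $R_0=1$ and $\tau_0=\tau$. As long as $\tau_{j-1}>\varepsilon^2\delta_j$, define
\[
N_j=\varepsilon^3\delta_jR_j,\qquad\tau_j=\tau_{j-1}-\varepsilon^4\delta_j\ge\tau_{j-1}/2 .
\]
As $\sum\delta_j=\infty$, there is a first $J$ with $\tau_{J-1}\le\varepsilon^2\delta_J$, and $J\geq2$. Define
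\[
\tau_J=0,\qquad N_J=\tau_{J-1}R_J/\varepsilon,\qquad\mu_J=\tau_{J-1}^2/\varepsilon^4\le1,
\]
and $\mu_j=\tau_j^2/(1+\tau_j^2)$ for $j<J$. For $1\le j<J$ we have $N_j\le2\varepsilon\tau_jR_j$, and $N_J=\varepsilon\sqrt{\mu_J}R_J$. For $1\le j\le J$ the definitions give
\begin{equation}\label{par}
(\tau_{j-1}-\tau_j)R_j=\varepsilon N_j,\qquad N_j\le\varepsilon\mathcal N(R_j),\qquad\sqrt{\mu_j}\ge N_j/R_j .
\end{equation}
They also give $N_j/N_{j-1}\ge(R_j/R_{j-1})^{3/4}$ for $j\ge2$. Hence, for $j\ge1$,
\begin{equation}\label{big}
N_j\ge cR_j^{3/4},\qquad\mu_jN_j\ge cR_j^{1/4}.
\end{equation}
So Lemma \ref{model} applies, in case (a) for $j<J$ and in case (b) for $j=J$, to the weights
\[
w_j=\tau_jx_1+N_jL(t_j),\qquad t_j=|x|_{\mu_j}/R_j,\qquad L(t)=\ell(\sqrt{1+t^2})-\ell(\sqrt{10}).
\]
Let $G_j$ be the corresponding functions $G$. We have $L\le-1/4$ on $[0,2]$, $L\ge1/4$ on $[4,\infty)$, and $L(t)\le2\log(et)$ for $t\ge1$. Since $\frac{\varepsilon^2}2|x|_{\mu_j}\le|x|_{\mu_{j-1}}\le2|x|_{\mu_j}$, we get for $j\ge1$
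\begin{equation}\label{nest}
6t_j\le t_{j-1}\le2(R_j/R_{j-1})t_j,\qquad R_jt_j\le|x|\le CR_j^{5/4}t_j .
\end{equation}

{\it Step 3: gluing.} Call $j$ \emph{active} at $x$ if $t_j\ge1$ and $t_{j+1}\le5$. The first condition is omitted for $j=0$ and the second for $j=J$. By \eqref{nest}, exactly $j-1$ and $j$ are active on $Z_j=\{1\le t_j\le5\}$, and exactly one index is active elsewhere. On $Z_j$,
\begin{equation}\label{cmp}
|w_{j-1}-\tau_jx_1|\le5\varepsilon N_j+2N_{j-1}\log(10eR_j/R_{j-1})\le N_j/8 .
\end{equation}
The last inequality holds for $j\ge2$ because $K$ is large, and for $j=1$ because $N_0\le R_1^{1/2}$ and $R_1$ is large. Consequently
\begin{equation}\label{gap}
w_j\le w_{j-1}-N_j/8\ \text{ if }1\le t_j\le2,\qquad w_{j-1}\le w_j-N_j/8\ \text{ if }4\le t_j\le5 .
\end{equation}
Let $w$ be the maximum of the active $w_j$, and $G$ the minimum of the active $G_j$. By \eqref{gap}, $w$ is continuous. It equals $w_0$ where $t_1\le1$, and $w_J$ near infinity. This gives (i), and \eqref{G} gives $G\ge c\jx^{-3}$.

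Where $t_1<1$, (ii) follows from $w(x)+w(-x)\le4N_0\log\jx$. Otherwise let $j$ be the largest index with $t_j\ge1$. By \eqref{cmp}, $w\le\tau_jx_1+2N_j\log(et_j)$. So $w(x)+w(-x)\le4N_j\log(e|x|/R_j)$, and (ii) follows from \eqref{tail} and \eqref{par}.

For (iii), take cutoffs $\chi_j$ that are supported where $j$ is active, equal $1$ where $t_j\ge2$ and $t_{j+1}\le4$, and have uniformly bounded derivatives. By \eqref{gap}, at each point there is a $j$ with $w=w_j$ and $\chi_j=1$. Apply Lemma \ref{model} to each $\chi_ju$, add, and use \eqref{gap} on the support of $[P,\chi_j]$. The left side of (iii) is then at most
\[
C\|e^wPu\|^2+C\sum_{j=1}^Je^{-N_j/4}\int_{Z_j}e^{2w}(|\nabla u|^2+|u|^2).
\]
On $Z_j$ we have $G\ge cR_j^{-4}$. By \eqref{big}, the sum is absorbed when $R_1$ is large.

Part (iv) is clear where $t_1<1$. Otherwise let $j$ be the largest index with $t_j\geq1$. We claim that $w\ge\tau_{j-1}R_j/4$. If $t_j\le5$, then $w\ge w_{j-1}\ge\tau_{j-1}x_1$. If $t_j>5$, then $w\ge\tau_jx_1+N_j/4$, where the first term suffices for $j<J$ and the second for $j=J$. This proves the claim. Now $\tau_{j-1}R_j\ge\max(\tau,\varepsilon N_j)$, and also $w\ge N_jL(t_j)$. Thus $w\ge\tau/4$, and $w\ge cN_j\log(et_j)\ge6\log\jx$ by \eqref{big} and \eqref{nest}. Averaging the two bounds gives (iv).

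In (v) we have $\delta(r)\ge cr^{-1/5}$ for large $r$, so the selection rule gives $R_{j+1}\le CR_j^5$ for $j\geq1$. Where $j<J$ is active, $|x|_{\mu_j}\le10R_{j+1}$. Hence $G_j\ge c\mu_jN_j(R_j/R_{j+1})^\alpha\jx^{-2}$. Also $G_J\ge c\mu_JN_J\jx^{-2}$. Now use \eqref{big}, $N_0=R_1^{1/2}$ and $\alpha\le1/20$.\bull

We shall use these estimates in dual form. Suppose $\|\jx^{-3/2}e^wu\|\le\delta\|e^wPu\|$ on $C_0^\infty$. By the Hahn--Banach theorem, $Pr=f$ has a solution with
\begin{equation}\label{dual}
\|e^{-w}r\|\le\delta\|\jx^{3/2}e^{-w}f\|,
\end{equation}
whenever the right side is finite.

\section{Completeness of Solutions}

An exponentially growing solution need not be square integrable against $\omega$. The product of two solutions growing in opposite directions is integrable, and it is this product that we approximate.

\begin{theorem}\label{comp}
Let $(V_j,A_j)$, $j=1,2$, satisfy \eqref{sr}, and assume \eqref{car}. For each $k\ge0$ there is a $\tau_*$ with the following property. Let $\tau\ge\tau_*$, $\theta\in\mathbb S^{n-1}$, and
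\[
P_ju_j=0,\qquad e^{-\tau\theta\cdot x}u_1\in L^2_{-k},\qquad e^{\tau\theta\cdot x}u_2\in L^2_{-k}.
\]
Then there are averaged scattering solutions $\phi^{(j)}_l$ of $P_j$ that tend to $u_j$ in $H^1_{\rm loc}$ as $l\to\infty$, and such that
\[
\int\omega(|x|)\,\Big|\partial^\sigma\phi_l^{(1)}\,\overline{\partial^{\sigma'}\phi_l^{(2)}}-\partial^\sigma u_1\,\overline{\partial^{\sigma'}u_2}\Big|\,dx\to0,\qquad|\sigma|,|\sigma'|\le1 .
\]
\end{theorem}
\pf Take $\theta=e_1$, $N_0=\max(2\Lambda,k+2)$ and $\tau_*=N_0/c_0$. Let $w$ be given by Lemma \ref{glue}; we shall let $R_1\to\infty$. Let $\chi=\chi_*(x/R_1)$, where $\chi_*$ is a fixed cutoff supported in the unit ball and equal to $1$ near $0$.

By (i) and \eqref{cac}, $e^{-w}\chi u_1$ and $e^{-w}\nabla(\chi u_1)$ stay bounded in $L^2$, and $\|\jx^{3/2}e^{-w}[P_1,\chi]u_1\|\to0$. By (iii), \eqref{dual} and \eqref{cac}, there are $r_1$ with
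\[
P_1r_1=[P_1,\chi]u_1,\qquad\|e^{-w}r_1\|+\|e^{-w}\nabla r_1\|\to0 .
\]
The function $\tilde u_1=\chi u_1-r_1$ solves $P_1\tilde u_1=0$. It is tempered, because $w=O(\log|x|)$ at infinity. Construct $\tilde u_2=\chi u_2-r_2$ in the same way, with the weight $w(-x)$.

Clearly $\tilde u_j\to u_j$ in $H^1_{\rm loc}$. By (ii) and the Cauchy--Schwarz inequality, every product that contains $r_1$ or $r_2$ tends to $0$ in $L^1(\omega\,dx)$. The remaining products converge by dominated convergence. So the conclusion holds with $\tilde u_j$ in place of $\phi^{(j)}_l$. Finally, approximate each $\tilde u_j$ by Lemma \ref{temp}, and recall that $\omega$ decays faster than every power.\bull

\section{Inverse Problem}

For orthonormal $\theta,\theta'$ put $\zeta_0=\theta+i\theta'$ and
\[
\mathcal Cf(x)=\frac1{2\pi}\int_{\R^2}\frac{f(x-y_1\theta-y_2\theta')}{y_1+iy_2}\,dy .
\]
Then $\zeta_0\cdot\nabla\mathcal Cf=f$ and $\sup|\mathcal Cf|\le C\sup\jx^\rho|f|$.

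\begin{lemma}\label{cgo}
There is a $k$ with the following property. Let $\zeta\cdot\zeta=-1$, ${\rm Re}\,\zeta=\tau\theta$, and $\zeta=\tau\zeta_0+O(1)$ as $\tau\to\infty$. For large $\tau$ the equation $Pu=0$ has a solution
\[
u=e^{\zeta\cdot x}(e^\Phi+r),\qquad\Phi=i\mathcal C(\zeta_0\cdot A),\qquad\|r\|_{L^2_{-k}}+\tau^{-1}\|\nabla r\|_{L^2_{-k}}\le C\tau^{-1/2}.
\]
\end{lemma}
\pf Let $A^\tau$ be $A$ mollified at scale $\tau^{-1/2}$. Then $\jx^\rho|A-A^\tau|\le C\tau^{-1/2}$ and $\jx^\rho|\nabla^2A^\tau|\le C\tau^{1/2}$. Put $b=\exp(i\mathcal C(\zeta_0\cdot A^\tau))$. Then $b-e^\Phi=O(\tau^{-1/2})$, both gradients are bounded, and
\[
e^{-\zeta\cdot x}P(e^{\zeta\cdot x}b)=Hb-2\zeta\cdot(\nabla-iA)b=O(\tau^{1/2}+|V|).
\]
Use Lemma \ref{model}(a) in the direction $\theta$, with $R=1$ and $N=\max(2\Lambda,n+2)$. It gives \eqref{dual} with $\delta=C/\tau$. Solving away the error and using \eqref{cac} proves the lemma with $k=2N$.\bull

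\begin{theorem}\label{main}
Let $n\ge3$, and let $(V_j,A_j)$, $j=1,2$, satisfy \eqref{sr}, \eqref{dif} and \eqref{car}. If $S_1(E)=S_2(E)$ for some $E>0$, then $V_1=V_2$ and ${\rm curl}A_1={\rm curl}A_2$ in $\R^n$.
\end{theorem}
\pf Given $\xi\in\R^n$, choose orthonormal $\theta,\theta'$ perpendicular to $\xi$. With $\sigma=(\tau^2+1-|\xi|^2/4)^{1/2}$, put
\[
\zeta_1=\tau\theta+i(\sigma\theta'+\xi/2),\qquad\zeta_2=-\tau\theta+i(\sigma\theta'-\xi/2).
\]
Let $u_j=e^{\zeta_j\cdot x}(e^{\Phi_j}+r_j)$ be given by Lemma \ref{cgo}, with $-\theta$ in place of $\theta$ for $j=2$. Then $\zeta_1+\bar\zeta_2=i\xi$ and $\Phi:=\Phi_1+\bar\Phi_2=i\mathcal C(\zeta_0\cdot a)$. By Lemma \ref{orth} and Theorem \ref{comp}, $B(u_1,u_2)=0$ for large $\tau$. Dividing by $\tau$ and letting $\tau\to\infty$ gives
\[
\int\zeta_0\cdot a\;e^{i\xi\cdot x}e^{\Phi}\,dx=0 .
\]
On each plane parallel to $\theta$ and $\theta'$, the factor $e^{i\xi\cdot x}$ is constant and $\Phi=O(|x|^{-1})$. Moreover,
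\[
i\zeta_0\cdot a\,(e^\Phi-1)=\zeta_0\cdot\nabla(e^\Phi-1-\Phi),
\]
and the right side has integral zero over each such plane. So the factor $e^\Phi$ can be dropped. Replacing $\theta'$ by $-\theta'$, we obtain $\theta\cdot\int ae^{i\xi\cdot x}dx=0$ for all $\theta\perp\xi$. Hence ${\rm curl}\,a=0$.

Thus $a$ is the gradient of a rapidly decreasing function. Such a gauge transformation does not change the scattering matrix \cite[Section 4]{we2}, so we may assume $A_1=A_2$. Then $\Phi=0$, and
\[
\int We^{i\xi\cdot x}\big(1+r_1e^{\bar\Phi_2}+\bar r_2e^{\Phi_1}+r_1\bar r_2\big)dx=0 .
\]
The terms that contain $r_1$ or $r_2$ tend to zero. For the last one, note that on a fixed ball multiplication by $W\in L^n$ is compact from $H^1$ to $L^2$, so $Wr_1=o(\tau^{1/2})$ in $L^2$ of that ball. Hence $\int We^{i\xi\cdot x}dx=0$ for all $\xi$, and $W=0$.\bull

\begin{corollary}
Assume \eqref{car}. Theorem 4.4 of \cite{we2} remains true if, for large $|x|$, the homogeneous expansion of $V_j$ converges to $V_j+O(\omega(|x|))$ instead of to $V_j$.
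\end{corollary}
\pf By \cite[Theorem 4.2]{wy}, the homogeneous terms of the two potentials and of the two fields agree. So $W=O(\omega)$ and the fields are equal outside a ball. In the gauge of \cite[Section 4]{we2}, $a$ then has compact support, and Theorem \ref{main} applies.\bull

In the plane there is no room to choose $\theta,\theta'\perp\xi$. We use all directions $\theta$ at once instead.

\begin{theorem}\label{plane}
Let $n=2$ and $A_1=A_2=0$. Let $V_1,V_2$ be bounded and satisfy \eqref{sr} and \eqref{dif}. Assume \eqref{car} and $m_k=O(k^{5/4})$. If $S_1(E)=S_2(E)$ for some $E>0$, then $V_1=V_2$.
\end{theorem}
\pf We may assume $m_k\ge k$, so that $|W|\le C\omega(|x|)$ everywhere. Let $u=\phi^{(2)}_{+,f}\not\equiv0$; note that $u\in C^1$. By Lemmas \ref{orth} and \ref{temp}, $Wu=P_1d$ with $d\in\bigcap_kH^2_k$. We shall show that $d(0)=0$. The argument uses $S_1=S_2$ only through Lemma \ref{orth}. It therefore applies after any translation, with $2m_k$ in place of $m_k$. So $d\equiv0$ and $Wu=0$. By unique continuation $u\ne0$ almost everywhere, whence $W=0$.

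Fix a large $R_1$ and $N_0=R_1^{1/2}$ in Lemma \ref{glue}. Let $w^\theta$ be the weight rotated so that $e_1$ goes to $\theta$. Below, constants do not depend on $\tau$ or $\theta$, and $\kappa=\tau^{-1}(\log\tau)^{1/2}$.

{\it Step 1: a pointwise estimate.} For $j=1,2$ and $|x|\le1$,
\begin{equation}\label{pt}
e^{\tau\theta\cdot x}|z(x)|\le C\kappa\|e^{w^\theta}P_jz\|,\qquad z\in\textstyle\bigcap_kH^2_k .
\end{equation}
To see this, take $\theta=e_1$ and $v=e^{\tau x_1}\chi z$, where $\chi$ is a cutoff equal to $1$ on $|x|\le1$ and supported in $|x|\le2$. Let $p(\xi)=|\xi|^2-1-\tau^2+2i\tau\xi_1$. By (iii), which extends to $z$ by density, $\|(|p|+\tau)\hat v\|\le C\|e^wP_jz\|$. Also $|p(\xi)|$ is at least $c(\tau+|\xi|)$ times the distance from $\xi$ to the two points $(0,\pm\sqrt{1+\tau^2})$. Hence $\|(|p|+\tau)^{-1}\|\le C\kappa$, and the Cauchy--Schwarz inequality bounds $\|\hat v\|_{L^1}$ as required.

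{\it Step 2: fundamental solutions.} In this step write $w=w^{-\theta}$. Let $\mathcal X$ be the completion of the real $C_0^\infty$ functions in the norm $\|e^wP_1z\|$. By \eqref{pt} there is a $z_\theta\in\mathcal X$ with
\[
(e^wP_1z_\theta,e^wP_1z)=z(0),\qquad z\in\mathcal X .
\]
Put $g_\theta=e^{2w}P_1z_\theta$. Then $P_1g_\theta=\delta_0$, and $g_\theta$ is orthogonal in $L^2(e^{-2w}dx)$ to all solutions of $P_1h=0$ in that space. We claim that
\begin{equation}\label{wt}
\|\jx e^{-w}g_\theta\|\le C\kappa .
\end{equation}
Let $b=\jx/\langle\delta x\rangle$ with $0<\delta<1$, and $Z=bz_\theta$. Both $bP_1z_\theta$ and $b^{-1}P_1(bZ)$ differ from $P_1Z$ by $O(\jx^{-1}(|Z|+|\nabla Z|))$, uniformly in $\delta$. By (iii) and (v), with $R_1$ large, $e^w$ times either difference has norm at most $\frac14\|e^wP_1Z\|$. The same estimates show that $Z,bZ\in\mathcal X$. Taking $z=bZ$ gives
\[
\tfrac7{16}\|e^wP_1Z\|^2\le Z(0)\le C\kappa\|e^wP_1Z\| .
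\]
So $\|be^{-w}g_\theta\|\le C\kappa$, and $\delta\to0$ gives \eqref{wt}.

By (i), $w'=w^{-\theta'}$ satisfies $|w-w'|\le C\tau|\theta-\theta'||x|$. Also $|w-w'|\le1$ everywhere if $\theta'$ is close enough to $\theta$. In that case $h=g_{\theta'}-g_\theta$ solves $P_1h=0$, and the two orthogonality relations give
\[
\|e^{-w}h\|^2=\int(e^{-2w}-e^{-2w'})\,g_{\theta'}h\,dx .
\]
Hence $\|e^{-w}h\|\le C\tau\kappa|\theta-\theta'|$, by \eqref{wt}.

{\it Step 3: comparison of directions.} Take $M$ equally spaced directions $\theta_i$, $i\in\mathbb Z/M$, where $M$ is a multiple of $12$ so large that Step 2 applies to neighbours. Put $g_i=g_{\theta_i}$. The differences $g_{i+1}-g_i$ are tempered solutions of $P_1h=0$. By Lemmas \ref{orth} and \ref{temp},
\[
v_i:=\mathcal R_-^{(2)}W(g_{i+1}-g_i)\in\textstyle\bigcap_kH^2_k,\qquad\sum_iv_i=0 .
\]
By (ii) and Step 2,
\begin{equation}\label{vi}
\|e^{w^{\theta_i}}Wg_i\|\le C\kappa,\qquad\|e^{w^{\theta_i}}P_2v_i\|\le C\tau\kappa/M .
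\end{equation}

Let $l$ run over the twelve multiples of $M/12$. Take a partition of unity $\chi_l(x)=\tilde\chi_l(\tau x)$, where $\tilde\chi_l$ is smooth and, for $|x|\ge1$, is homogeneous of degree zero and supported within an angle $\pi/6$ of $\theta_l$. Put $v^l=\sum_{0\le i<l}v_i$, so that $P_2v^l=W(g_l-g_0)$. Then
\begin{equation}\label{d0}
d(0)=\int g_0Wu=\sum_l\int\chi_lg_lWu-\int\sum_lv^l\,[P_2,\chi_l]u .
\end{equation}
The first sum is $O(\kappa)$, by \eqref{vi}, (i) and (iv).

In the last integrand $\sum_l[P_2,\chi_l]u=0$. At each point $x$ we may therefore replace $v^l$ by $v^l-v^{l'}$, where $l'$ is a fixed index with $\chi_{l'}(x)\ne0$. In the nonzero terms, this difference is a sum of terms $\pm v_i$ for which $x$ belongs to
\[
\Gamma_i=\{x\cdot\theta_i\ge|x|/2\}\cup\{|x|\le1/\tau\}.
\]
On $\Gamma_i\cap\{|x|\le1\}$, \eqref{pt} and \eqref{vi} give $|v_i|\le C\tau\kappa^2M^{-1}e^{-\tau|x|/2}$, while $|[P_2,\chi_l]u|\le C\min(\tau,1/|x|)^2$. Integrating and summing over $i$ yields $O(\tau\kappa^2)$. On $\Gamma_i\cap\{|x|\ge1\}$ we use (iii), (iv), \eqref{vi} and $u\in H^1_{-1}$, and obtain $O(\tau\kappa e^{-\tau/8})$ in total. Thus $d(0)=O(\tau^{-1}\log\tau)$. Letting $\tau\to\infty$ gives $d(0)=0$.\bull

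\section{Transparent Potentials}

\begin{theorem}\label{trans}
Let $n\ge2$, $E>0$ and $\sum1/m_k<\infty$. There is a real, bounded, radial potential $V\not\equiv0$, smooth away from the origin, with $|V(x)|\le C\omega(|x|)$ and $S(E)=I$.
\end{theorem}
\pf Let $E=1$. Put $\gamma=2$ if $n$ is even and $\gamma=3/2$ if $n$ is odd. In this section $\partial=r\,d/dr$ and $D=\partial^2+r^2$. We write $\partial_1$ for $\partial$ acting on the first variable of a kernel. Let $\mathcal H_r=L^2((r,\infty),dt/t)$, with norm $\|\cdot\|_r$, and $\mathcal H=\mathcal H_0$.

{\it Step 1: a kernel that commutes with $D$.} Let $a_k=\min(3/m_k,\delta)$, with $\delta$ so small that $\sum a_k\le1/16$. For a small $\varepsilon>0$ put
\[
g(\lambda)=\varepsilon\cos\frac{5\lambda}2\prod_k\Big(\frac{\sin a_k\lambda}{a_k\lambda}\Big)^8=\int h(c)e^{ic\lambda}dc .
\]
Here $h\ge0$ is even, smooth and supported in $2\le|c|\le3$. Since $a_k=3/m_k$ for all but finitely many $k$,
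\[
|g(\lambda)|\le C\varepsilon\,\omega(3|\lambda|)^8e^{3|{\rm Im}\lambda|}.
\]
Define the real symmetric kernel $F(r,s)=\mathcal F(rs,\,r/s+s/r)$, where
\begin{equation}\label{F}
\mathcal F(a,b)=\frac1{2\pi i}\int_{{\rm Re}\,z=1}z^{\gamma}g(iz)\,e^{(bz-a/z)/2}\,\frac{dz}z .
\end{equation}
The function $\mathcal F$ is smooth, and entire in $a$. With $a=rs$ and $b=r/s+s/r$, the operators $D_r$, $D_s$ and $(z\,d/dz)^2-z^2$ give the same result on the exponential in \eqref{F}. Hence $D_rF=D_sF$. Moreover, this kernel is again of the form \eqref{F}, with $h$ replaced by another smooth function supported in $2\le|c|\le3$.

For $b\ge12$ we can bend the contour into a loop around the negative axis. Schl\"afli's integral \cite[Section 6.2]{wa} then gives
\begin{equation}\label{bes}
\mathcal F(a,b)=\int h(c)(b-2c)^{-\gamma}\varrho^\gamma J_{-\gamma}(\varrho)\,dc,\qquad\varrho^2=a(b-2c)=r^2+s^2-2crs .
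\end{equation}
The function $\varrho^\gamma J_{-\gamma}(\varrho)$ is entire in $\varrho^2$, and it and its derivatives are $O(\langle\varrho\rangle^{\gamma-1/2})$. So, for $r\le s$ and $b\ge12$,
\[
|F|+|\partial_1F|\le C\varepsilon\langle r\rangle(r/s)^\gamma\langle s\rangle^{\gamma-1/2}.
\]
For $1\le r\le s$ we instead move the contour to the right half of the circle $|z|=r/3$, continued along the imaginary axis. There the exponential has modulus at most $e^{-3{\rm Re}z}$, so $|F|+|\partial_1F|\le C\varepsilon s\,\omega(r)^7$. This, and the smoothness of $\mathcal F$, extend the previous bound to $b\le12$. Taking the geometric mean of the two bounds, with weights $3/4$ and $1/4$, in the last case below, we obtain
\begin{equation}\label{Fb}
|F(r,s)|+|\partial_1F(r,s)|\le C\varepsilon
\begin{cases}(r/s)^\gamma,&r\le s\le1,\\ r^\gamma s^{-1/2},&r\le1\le s,\\ \omega(r)s^{-1/8},&1\le r\le s.\end{cases}
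\end{equation}
The kernel $D_sF$ obeys the same bounds with $1/r$ in place of $\omega(r)$. By Schur's test on $(0,1)^2$ and the Hilbert--Schmidt norm elsewhere, $F$ has norm $O(\varepsilon)$ on $\mathcal H$. Formula \eqref{bes} also shows that $r\mapsto F(r,\cdot)$ is smooth with values in $\mathcal H$.

If $y,z,Dy,Dz\in\mathcal H_1$, Green's formula shows that $[y,z]=\lim_{t\to\infty}(y\,\partial z-z\,\partial y)$ exists and is continuous in the graph norms. Put $\eta(r)=r^\gamma g(r)$. For fixed $r$ and $s\to\infty$ we have $\varrho=s-cr+O(1/s)$. As $h$ is even, \eqref{bes} gives
\[
F(r,s)=\eta(r)J_{-\gamma}(s)+O(s^{-3/2}),
\]
and this may be differentiated once in $s$. Let $\mathcal Y$ be the set of smooth $y$ for which $y$, $y'$ and $Dy$ are $O(t^{-1/2})$ at infinity. Then $F(\cdot,s)\in\mathcal Y$, and
\begin{equation}\label{bc}
[F(r,\cdot),y]=\eta(r)[J_{-\gamma},y]\quad(y\in\mathcal Y),\qquad[J_{-\gamma},F(\cdot,s)]=0 .
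\end{equation}

{\it Step 2: the potential.} For small $\varepsilon$ the equation
\begin{equation}\label{mar}
K(r,s)+F(r,s)+\int_r^\infty K(r,t)F(t,s)\frac{dt}t=0,\qquad s>0,
\end{equation}
has a unique solution $K(r,\cdot)\in\mathcal H$, and $\|K(r,\cdot)\|_r\le2\|F(r,\cdot)\|_r$. The equation is also uniquely solvable in $\mathcal H\cap C^l(I)$, for every $l$ and every compact interval $I\subset(0,\infty)$. On that space its operator depends on $r\in I$ in a $C^l$ way. So $K$ is smooth, and $r\mapsto K(r,\cdot)$ is smooth with values in $\mathcal H$. Put
\[
k(r)=K(r,r),\qquad q=-2\partial k,\qquad V(x)=q(|x|)/|x|^2 .
\]
Differentiating \eqref{mar} in $r$ and using the symmetry of $F$, we find
\begin{equation}\label{dk}
\partial k=-2\partial_1F(r,r)-2\int_r^\infty K(r,t)\,\partial_1F(r,t)\frac{dt}t-k^2 .
\end{equation}
By \eqref{Fb}, $|k|+|q|\le C\omega(r)$ for $r\ge1$.

To bound $V$ near the origin, compare $F$ with $F^0(r,s)=\mathcal F(0,r/s+s/r)$. This kernel is homogeneous of degree zero, and $|F^0|+|\partial_1F^0|\le C\varepsilon(r/s)^\gamma$ for $r\le s$. The corresponding $k^0$ is constant, so the right side of \eqref{dk} vanishes for $F^0,K^0$. Let $e(t)=\min(t,1)$. For $t\le s$, \eqref{bes} and \eqref{Fb} give
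\[
|(F-F^0)(t,s)|+|\partial_1(F-F^0)(t,s)|\le e(t)e(s)\Sigma(t,s).
\]
Here $\Sigma$ is the symmetric kernel that equals, in the three regions of \eqref{Fb}, a constant times $(t/s)^{\gamma-1}$, $t^{\gamma-1}s^{-1/2}$ and $(t/s)^\gamma+\omega(t)s^{-1/8}$. As $\gamma>1$, it is bounded on $\mathcal H$, and $\sup_{r\le1}\|\Sigma(r,\cdot)\|_r<\infty$. For the same reason, $F$ and $F^0$ have norm $O(\varepsilon)$ with respect to the norms $\|e^{\pm1}y\|_r$.

Let $r\le1$. Each of $F$, $F^0$, $\partial_1F$, $\partial_1F^0$, and hence each of $K$, $K^0$, satisfies
\begin{equation}\label{eK}
\|e(\cdot)X(r,\cdot)\|_r\le Cr
\end{equation}
when substituted for $X$. Subtracting the two equations \eqref{mar} now gives $\|e^{-1}(K-K^0)(r,\cdot)\|_r\le Cr$. It follows that $k-k^0=O(r^2)$, and that the other terms of \eqref{dk} differ by $O(r^2)$ from their counterparts for $F^0$. So $q=O(r^2)$, and $V$ is bounded.

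Next, $V\not\equiv0$. For $j>\gamma$, the $j$th Taylor coefficient of $\mathcal F(\cdot,2)$ is a nonzero multiple of $\int h(c)(1-c)_+^{j-\gamma}dc>0$. Hence $F(r,r)\not\equiv0$. Since $k=-F(r,r)+O(\varepsilon^2)$, we have $k\not\equiv0$ for small $\varepsilon$. As $k\to0$ at infinity, $q\not\equiv0$.

{\it Step 3: intertwining.} Define
\[
Uy(r)=y(r)+\int_r^\infty K(r,t)y(t)\frac{dt}t,\qquad\Theta(r,t)=(D_r-q(r)-D_t)K(r,t).
\]
By \eqref{Fb} for $F$ and $D_sF$, the integral in \eqref{mar} converges in the graph norm of $D_s$ on $(1,\infty)$. So $\Theta(r,\cdot)\in\mathcal H_r$, and \eqref{bc} gives $[K(r,\cdot),y]=-U\eta(r)\,[J_{-\gamma},y]$ for $y\in\mathcal Y$. Differentiating $Uy$ twice and integrating by parts in $UDy$, we obtain
\[
(D-q)Uy-UDy=\int_r^\infty\Theta(r,t)y(t)\frac{dt}t+[J_{-\gamma},y]\,U\eta .
\]
Take $y=F(\cdot,s)$. Then $Uy=-K(\cdot,s)$ and $UDy=-D_sK(\cdot,s)$, and the last term vanishes by \eqref{bc}. So $\Theta(r,\cdot)$ solves the homogeneous version of \eqref{mar}, and $\Theta=0$. Thus
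\begin{equation}\label{int}
(D-q)Uy=U\big(Dy+[J_{-\gamma},y]\,\eta\big),\qquad y\in\mathcal Y .
\end{equation}

{\it Step 4: the scattering matrix.} Let $\nu=l+(n-2)/2$, $l=0,1,\dots$. Then $\nu+\gamma$ is an integer, and $c_\nu:=[J_{-\gamma},J_\nu]=\frac2\pi\sin\frac{\pi(\nu+\gamma)}2$. Put
\[
y_\nu(r)=J_\nu(r)+\frac{\pi c_\nu}2\int_r^\infty\big(Y_\nu(r)J_\nu(t)-J_\nu(r)Y_\nu(t)\big)\eta(t)\frac{dt}t .
\]
Then $(D-\nu^2)y_\nu=-c_\nu\eta$, and $y_\nu-J_\nu$ decreases rapidly with its derivative. By \eqref{int}, $(D-q-\nu^2)Uy_\nu=0$.

If $c_\nu\ne0$, then $\nu+\gamma-1$ is an even nonnegative integer. In that case $t^{\gamma-1}J_\nu(t)$ extends to an even tempered function with Fourier transform supported in $[-1,1]$. As $h$ vanishes near that interval, $\int_0^\infty J_\nu\eta\,dt/t=0$. Since $\eta=O(t^\gamma)$, it follows that $y_\nu$ is bounded near $0$, for every $\nu$. Then $\|e^{-1}y_\nu\|_r\le C/r$, and by \eqref{eK} $Uy_\nu$ is bounded near $0$. As $q=O(r^2)$, $Uy_\nu$ is the regular solution of the radial equation.

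Let $Y$ be a spherical harmonic of degree $l$, and put
\[
u=|x|^{1-n/2}\,Uy_\nu(|x|)\,Y(x/|x|),\qquad u_0=|x|^{1-n/2}J_\nu(|x|)\,Y(x/|x|).
\]
Then $Pu=0$ in $\R^n$, and $u_0=\phi_{0,f}$ with $f$ a nonzero multiple of $Y$. The difference $u-u_0$ decreases rapidly and satisfies $P(u-u_0)=-Vu_0$, so it lies in every $H^2_k$. Hence $u=\phi_{+,f}$, and
\[
(Vu,\phi_{0,f'})=-(P_0(u-u_0),\phi_{0,f'})=0\quad\text{for all }f'.
\]
By \eqref{S}, $SY=Y$. The spherical harmonics span a dense subspace, so $S=I$.\bull

\end{document}
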